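\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\theoremstyle{remark}
\newtheorem{ex}[defn]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{logdet}
\DeclareMathOperator{\st}{st}

\title{Epimorphisms from alternating knot groups do not increase the hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the group of an alternating knot $K$ maps onto the group of any hyperbolic knot $K'$, then the volume of $K'$ is at most that of $K$. The epimorphism may have degree zero. The proof compares the $L^2$-torsions of the two knots by counting spanning trees in covers of a Cayley graph.
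\end{abstract}

\maketitle

\section{Introduction}

In the seventies, Simon asked whether a knot $K'$ must be simpler than a knot $K$ when there is an epimorphism $G_K \to G_{K'}$ between their groups \cite[Problem 1.12]{Kir}. One form of this question is whether $\vol(K') \leqslant \vol(K)$, where $\vol$ is the total volume of the hyperbolic pieces of the exterior. We refer to \cite{Kit} for a survey of such problems.

By the work of Gromov and Thurston \cite{Gr}, the answer is positive when the epimorphism comes from a proper map of nonzero degree. However, epimorphisms which kill the longitude already occur between two-bridge knots \cite{ORS}, and the fundamental class says nothing about them.

In 2012, Agol and Liu \cite{AL} proved that $K$ has only finitely many targets $K'$, and bounded $\vol(K')$ by the presentation length of $G_K$. In 2026, S\'anchez-Peralta \cite{SP} proved the inequality for the genus by means of $L^2$-Betti numbers, completing work of Friedl and L\"uck \cite{FL}. In the same year, Agol and Ren \cite{AR} obtained a volume inequality for a different order, the ribbon concordance of fibered knots.

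Here we answer the volume question for alternating knots and arbitrary hyperbolic targets.

\begin{thm}[Main theorem] \label{main}
Let $K$ be an alternating knot and $K'$ a hyperbolic knot. If there is an epimorphism $G_K \to G_{K'}$, then $\vol(K') \leqslant \vol(K)$.
\end{thm}

Nothing is assumed about the diagrams of $K'$, its Alexander polynomial (which may be trivial), or the image of the peripheral subgroup. The diagram of $K$ only serves to produce a \emph{coherent} presentation, one in which the terms of lowest degree of the Alexander determinant do not cancel (Definition \ref{def coherent}). We will thus prove the following.

\begin{thm} \label{general}
Let $K$ be a knot whose group has a coherent presentation, and let $K'$ be hyperbolic or fibered. If there is an epimorphism $G_K \to G_{K'}$, then $\vol(K') \leqslant \vol(K)$.
\end{thm}

We do not settle the question for arbitrary $K$. Section \ref{s open} explains where the hypotheses are used.

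By a theorem of L\"uck and Schick \cite{LS}, both volumes are given by Fuglede--Kadison determinants. We pass from the Cayley graph of $G_{K'}$ to that of $G_K$ through a sequence of random covers, using two operations. The first cuts along sparse levels of a height function, in the spirit of Howie's towers \cite{Ho} and of Agol's fibering criterion \cite{Ag}. The second frees the edges along a cut from their relations. It rests on the diamagnetic inequality for determinants \cite{BFS} and on an iteration of small covers, a device which Csikv\'ari used for matchings \cite{Cs}. The link between these determinants and spanning trees is due to Lyons \cite{Ly}.

Section \ref{s prelim} gathers the tools and sets up the induction. Sections \ref{s cut} and \ref{s seed} treat the two operations, and Section \ref{s main} proves Theorems \ref{main} and \ref{general}. The technical Proposition \ref{prop free} is proven in Section \ref{s free}, and Section \ref{s open} lists some open questions.

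\section{Preliminaries} \label{s prelim}

We fix knots as in Theorem \ref{general} and an epimorphism from $G=G_K$ to $H=G_{K'}$. We denote by $\phi$ the compatible abelianizations of both groups, and put $H'=[H,H]$.

\subsection{Knot groups}

We write $\ld_L A$ for the logarithm of the Fuglede--Kadison determinant of a matrix $A$ over a group $L$, with the value $-\infty$ if $A$ is not injective on $\ell^2$. Knot groups are residually finite and locally indicable \cite{AFW}. We will use the following facts, where $L$ is a subgroup of a knot group.

\begin{itemize}
\item[(K1)] The von Neumann rank of a matrix over $\Z L$ is its rank over a skew field containing $\Z L$ \cite{JL}. In particular it is an integer.
\item[(K2)] A square matrix over $\Z L$ whose augmentation has nonzero determinant is injective \cite{SP}.
\item[(K3)] An injective square matrix $A$ over $\Z L$ has $\ld_L A\geqslant 0$ \cite[Chapter 13]{Lu}.
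\item[(K4)] Take a deficiency one presentation of the group of a knot, and delete from its Fox matrix the derivatives with respect to a generator $t$ with $\phi(t)\neq 0$. If the resulting matrix is injective, its $\ld$ is the volume divided by $6\pi$. This combines \cite{LS} and \cite{DW}; see \cite[Section 2]{BA} for this formulation.
\end{itemize}

A subgroup of $L \leqslant H$ is called \emph{open} if it contains $L\cap H_1$ for some subgroup $H_1$ of finite index in $H$.

\begin{lem} \label{lem retract}
Let $A\leqslant H'$ be finitely generated and let $\chi\colon A\to \Z$ be a homomorphism. There are a normal subgroup $H_1$ of finite index in $H$ and a homomorphism $\psi\colon H'\cap H_1\to\Z$ such that $\psi=\chi$ on $A\cap H_1$, and $\psi^{-1}(M\Z)$ is open for all $M\geqslant 1$.
\end{lem}

\begin{proof}
If $K'$ is fibered, then $H'$ is free of finite rank and all its finite index subgroups are open. By M.~Hall's theorem, one of them retracts onto $A$.

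Otherwise $K'$ is hyperbolic, and $H'$ is not finitely generated by Stallings' theorem. A virtual fiber subgroup contained in $H'$ would have finite index in $H'$, so $A$ is not a virtual fiber. By the tameness and covering theorems $A$ is geometrically finite. By the work of Wise it is then a retract of a finite index subgroup of $H$; see \cite{AFW} for these results.

In both cases we compose $\chi$ with the retraction.
\end{proof}

\subsection{Coherent presentations}

Let $\langle t,z_1,\ldots,z_k \mid r_1,\ldots,r_k\rangle$ be a presentation of $G$ in which $t$ is a meridian, and let $\nu$ be the total length of the relators. The \emph{incidence graph} $\Gamma$ has vertices $r_i$ and $z_j$, and one edge from $r_i$ to $z_j$ for each occurrence of $z_j^{\pm1}$ in $r_i$. Each occurrence contributes a term $\pm g$ to the Fox derivative $\partial r_i/\partial z_j$. For a subgraph $B$ with a perfect matching, let $F_B$ be the square matrix formed by the terms of $B$. The augmentation of $F=F_\Gamma$ has determinant $\pm1$.

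The determinant of the augmentation of $F_B$ is a sum of signs, one for each perfect matching of $B$. We call $B$ \emph{coherent} if these signs are all equal. A \emph{weight} on $B$ is an integer $1$-cochain $\omega\geqslant 0$ whose zero set $B_\omega$ contains a perfect matching of $B$. If $B$ is coherent, then so are $B_\omega$ and its components.

The next lemma is Egerv\'ary's theorem on the assignment problem.

\begin{lem} \label{lem weight}
Every integer $1$-cochain $a$ on $B$ is cohomologous to a weight $\omega\leqslant(\nu+1)\max|a|$.
\end{lem}

\begin{proof}
Choose a perfect matching minimizing $a$, and add to $B$ the reverses of its edges, with lengths $-a$. No directed cycle has negative length. Let $u(v)\leqslant 0$ be the least length of a directed path ending at $v$. On an edge from $r$ to $z$, put $\omega=a+u(r)-u(z)$.
\end{proof}

\begin{defn} \label{def coherent}
Let $\omega$ be a weight on $\Gamma$ cohomologous to the cochain $\pm g\mapsto\phi(g)$. The presentation is \emph{coherent} if $\Gamma_\omega$ is coherent. Equivalently, the perfect matchings which give the terms of lowest degree in the determinant of the abelianization of $F$ all have the same sign.
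\end{defn}

\begin{ex} \label{ex alternating}
In the Dehn presentation of a diagram, let $t$ be a region adjacent to the unbounded one. The perfect matchings of $\Gamma$ are the Kauffman states. If the diagram is alternating, states of equal degree have equal signs \cite{Ka,OS}. Hence the presentation is coherent.
\end{ex}

From now on the presentation is coherent. Let $X$ be the Cayley graph of $H$ for the images of $t,z_1,\ldots,z_k$. A \emph{cell} in $X$, or in a cover of $X$, is a closed path spelling a relator. The cells and the $z$-edges of $X$ are the vertices of an $H$-cover $\widetilde\Gamma$ of $\Gamma$.

A \emph{finite block} of type $B$ in a cover of $X$ is a set of cells, $z$-edges and occurrences forming an isomorphic lift of a connected coherent subgraph $B$. Take one disk for each of its cells, and glue the disks along these occurrences. We get a complex $U$ homotopy equivalent to $B$. The remaining boundary arcs, some of which may spell the empty word, form a graph $R$ called the \emph{rim}.

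The boundary map of $(U,R)$ is the augmentation of $F_B$. Hence $H_2(U,R)=0$, and $H_1(U,R)$ is finite of order at most $\nu!$. In particular $R$ is connected. For each edge $e$ of the block we fix a path $w_e$ in the rim with the same endpoints as $e$.

\subsection{Networks and determinants}

A \emph{network} is a unimodular random rooted graph of bounded degree, with marks \cite{AlL}. The \emph{density} of an invariant set of edges is the expected number of its edges which start at the root. Independent random marks preserve unimodularity. So do regular covers defined without reference to the root, since they inherit involution invariance.

Equivariant bounded operators form a von Neumann algebra with a finite trace \cite[Section 5]{AlL}, so $\ld$ is defined for them. A matrix is \emph{square} if its two index sets have the same density. The determinant is multiplicative, also on log-integrable affiliated operators \cite{HS}. It is monotone on positive operators, and satisfies the block triangular formula and the inequalities of Hadamard and Fischer.

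Fix $c\geqslant1$. We give the $t$-edges conductance $c$, and all other edges conductance $1$. A path is identified with its chain in the $\ell^2$-space of the edges, each coordinate being divided by the square root of the conductance. Let $Z(Y)$ be the closed span of the closed paths of a graph $Y$. Its orthogonal complement consists of the \emph{gradients} of functions of finite energy (cf.\ \cite{BLPS}). Let $\Pi=\Pi^Y$ be the projection onto the gradients. For an invariant set $S$ of edges, we write $\Pi_S$ for the compression of $\Pi$ to $S$, and
$$\kappa(Y,S)=-\ld \Pi_S\geqslant 0 .$$

\begin{lem} \label{lem kappa}
(1) Let $\partial$ be a bounded matrix whose rows span $Z(Y)$. Suppose that its columns outside $S$ form a square matrix $A$ with $\ld A>-\infty$. Then $\kappa(Y,S)=\ld(\partial\partial^*)-2\ld A$.

(2) Let $S'$ be disjoint from $S$, and let $\Pi^0$ be the projection onto the gradients vanishing on $S$. Then $\kappa(Y,S\cup S')=\kappa(Y,S)-\ld\Pi^0_{S'}\geqslant\kappa(Y,S)$.

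(3) Let $Y_n\to Y$ be covers of networks. Suppose that, for each radius, they are injective on the ball around the root with probability tending to $1$. Then $\liminf\kappa(Y_n,S)\geqslant\kappa(Y,S)$.
\end{lem}

\begin{proof}
(1) Write $\partial=A(\Phi,1)$ with $\Phi$ affiliated. The gradients form the graph of $-\Phi$. Hence $\Pi_S=(1+\Phi^*\Phi)^{-1}$, while $\partial\partial^*=A(1+\Phi\Phi^*)A^*$.

(2) The restriction of $\Pi$ to $\ell^2(S)\oplus\ell^2(S')$ is block triangular for the decomposition $\Pi=(\Pi-\Pi^0)+\Pi^0$.

(3) Let $\Delta_r$ be the sum of the rank one operators defined by the closed paths of length at most $r$, scaled by a constant so that $\Delta_r\leqslant 1$. Then $\Pi\leqslant(1-\Delta_r)^m$, and the right side has finite range. For $\delta>0$, the number $\ld(\delta+((1-\Delta_r)^m)_S)$ for $Y_n$ thus converges to the one for $Y$. Now let $m\to\infty$, $r\to\infty$ and $\delta\to0$, in this order.
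\end{proof}

Let $N$ be an invariant subgraph and $T$ an invariant set of other edges, of conductance $1$. Suppose that the endpoints of each $e\in T$ are joined by a path $\gamma_e$ of bounded length in $N$. The matrix $\mathcal R(e,e')=\langle\Pi^N\gamma_e,\gamma_{e'}\rangle$ does not depend on these paths. We put
$$I(T|N)=\ld(1+\mathcal R).$$
This number does not decrease when $T$ is enlarged. Nor does it decrease when edges not used by the paths are removed from $N$, since $Z(N)$ then shrinks.

\subsection{Layers}

\begin{defn}
A \emph{layer} $(P,E,L,\G)$ consists of a subgraph $P\subset X$, a set $E$ of $z$-edges of $P$, a subgroup $L\leqslant H$ preserving both, and a union $\G=\G L$ of cosets of a finite index normal subgroup of $H$. We require that:
\begin{itemize}
\item $E/L$ is finite, and the sets $gE$ for $g\in\G/L$ are disjoint;
\item $(P,E)$ is \emph{tight}: every element of $Z(P)$ vanishing on $E$ lies in $Z(P\setminus E)$.
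\end{itemize}
The graphs $gP$ are the \emph{patches} of the layer, and the elements of the sets $gE$ are its \emph{edges}. We write $\iota$ for the density of $\G$ in $H$, so that the edges have density $\iota|E/L|$.
\end{defn}

We may replace $L$ by an open subgroup $L_1$ without changing the patches. Indeed, a choice of coset representatives in a finite quotient of $H$ gives $\G_1\subset\G$ with $\G_1/L_1=\G/L$. This divides $\iota$ by $[L:L_1]$.

We use two kinds of layers, each with a family of \emph{chosen cycles}.

A \emph{block layer} of type $B$, where $B$ is coherent or equal to $\Gamma$, has an $L$-invariant family of chosen cells in $P$. These cells, the set $E$, and all the occurrences of edges of $E$ in these cells must form a union of components of the preimage of $B$ in $\widetilde\Gamma$. By (K2), the $E$-parts of the cells form an injective square matrix. We define
$$\tau(P,E,L)=\inf \frac{\ld_{L_1}A}{[L:L_1]}\geqslant0 .$$
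Here $L_1$ ranges over the open subgroups of $L$, and $A$ over the injective square matrices over $\Z L_1$ whose rows are $E$-parts of finite cycles of $P$. The product $\iota\tau$ is unchanged when $L$ is replaced by an open subgroup.

A \emph{seed layer} has an $L$-invariant set of \emph{sources} in $E$, and finitely many $L$-orbits of chosen closed paths in $P$. Their $E$-parts must span a dense subspace of the $E$-parts of $Z(P)$. Their coordinates on the non-source edges of $E$ must form an injective square matrix. If these orbits have lengths $\ell_1,\ell_2,\ldots$, the \emph{price} of the layer is
$$\iota\Big(8|E/L|+2\sum_j\log\ell_j\Big).$$

By tightness, $Z(P)\ominus Z(P\setminus E)$ injects into $\ell^2(E)$. Comparing dimensions, we see that in both cases the chosen cycles and $Z(P\setminus E)$ together span $Z(P)$.

\subsection{States}

\begin{defn}
A \emph{state} consists of a finite list of block layers and seed layers with disjoint edges, and of a network $Y$ covering $X$. The covering map is given up to translation by a finite index normal subgroup $H_0$ preserving each $\G$, and the root is uniform in $H/H_0$. (We shrink $H_0$ when needed, by a uniform random choice.) We require the following.
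\begin{itemize}
\item[(S1)] For each layer, $gP\setminus gE$ consists of $t$-edges and edges of earlier layers. Each of its components is a tree or lies in a patch of an earlier layer.
\item[(S2)] Closed paths in patches lift to closed paths in $Y$, called \emph{patch loops}.
\item[(S3)] Each $z$-edge of $Y$ outside the layers is either marked as \emph{free} or belongs to exactly one marked finite block. The blocks have \emph{ranks} in a finite ordered set, and an edge of a block can only lie on the rim of blocks of higher rank.
\item[(S4)] The patch loops and the loops $ew_e^{-1}$ normally generate $\pi_1(Y)$.
\end{itemize}
\end{defn}

Let $n$ be the number of layers, and let $D_j\subset Y$ consist of the $t$-edges and the edges of the first $j$ layers. Let $N$ be the union of $D_n$ and the free edges, and $T$ the set of edges of finite blocks. Let $S$ consist of the $t$-edges, the sources and the free edges. The \emph{value} of the state is
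$$\kappa(Y,S)+\sum_{\text{block layers}}2\iota\tau-\sum_{\text{seed layers}}\text{price}.$$
Its \emph{waste} is the total density of the free edges and the edges of seed layers.

\begin{lem} \label{lem state}
(1) The graph $N$ is connected and each free edge separates it. The components of $D_j$ are determined by the first $j$ layers, and they are covers of finitely many types of the components of a finite graph, all regular.

(2) The chosen cycles of the first $j$ layers span $Z(D_j)$. Their columns outside $S$ form an injective square matrix, block triangular with one diagonal block of nonnegative $\ld$ for each layer.

(3) We have $\kappa(Y,S)=\kappa(D_n,S\cap D_n)+I(T|N)$.
\end{lem}

\begin{proof}
Let $\widehat D_j$ be $D_j$ with disks attached along the patch loops of the first $j$ layers. It is obtained from $\widehat D_{j-1}$ by gluing simply connected spaces along subgraphs, whose components are $\pi_1$-trivial by (S1). Hence each component of $\widehat D_{j-1}$ is $\pi_1$-injective in $\widehat D_j$. Adding free edges is $\pi_1$-injective too, and adding an edge $e$ with the relation $e=w_e$ changes nothing. By (S4) all these components are simply connected. So the components of $\widehat D_j$ are the universal covers of those of the corresponding complex over $H_0\backslash X$, and (1) follows.

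Point (2) follows from (1), tightness and (K3), by induction on $j$. For (3), add the cycles $e-\gamma_e$, $e\in T$, to the chosen cycles. In Lemma \ref{lem kappa} (1), their Schur complement in $\partial\partial^*$ is $1+\mathcal R$.
\end{proof}

\begin{prop} \label{prop free}
Consider a state whose last layer is a seed layer, with edges of density $d$, and let $\varepsilon>0$. There is a state whose list is obtained by dropping this layer, whose waste is larger by at most $\varepsilon$, and whose sets $T',N'$ satisfy
$$I(T'|N')\geqslant I(T|N)-8d-\varepsilon .$$
\end{prop}

The proof is postponed to Section \ref{s free}.

\section{Cutting a block layer} \label{s cut}

Let $(P,E)$ be tight, and let $E'\subset E$ be a finite union of orbits of a subgroup $L_0\leqslant L$. Put $P[E']=(P\setminus E)\cup E'$, and let $V(E')$ be the space of gradients on $P[E']$ supported on $E'$. The pair $(P[E'],E')$ is clearly tight.

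\begin{lem} \label{lem tight}
Let $E'\subset E''$ be two such sets, with $\dim_{L_0}V(E')=\dim_{L_0}V(E'')$. If $Z(P[E''])$ has dense image in $\ell^2(E''\setminus E')$, then $(P[E''],E''\setminus E')$ is tight.
\end{lem}

\begin{proof}
The space $Z(P[E'])\ominus Z(P\setminus E)$ injects into $\ell^2(E')$, with image dense in $V(E')^\perp$. The same holds for $E''$. Thus $Z(P[E''])\ominus Z(P[E'])$ has the same finite dimension as $\ell^2(E''\setminus E')$. It maps to this space with dense image, hence injectively.
\end{proof}

A block layer of type $B$ is \emph{graded} if there are a weight $\omega$ with $B_\omega$ coherent, a nonzero homomorphism $\psi\colon L\to\Z$ with all $\psi^{-1}(M\Z)$ open, and an integer function $h$ on the chosen cells and on $E$, with the following properties. We have $h(gx)=h(x)+\psi(g)$, and $h(\text{cell})-h(\text{edge})=\omega$ on each occurrence.

\begin{lem} \label{lem split}
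Suppose that the last layer of a state is a block layer of coherent type $B$, with $L\leqslant H'$. Without lowering the value or changing the waste, we can replace it by finitely many block layers whose types are components of $B$. Each of them is either graded with $\omega\neq0$, or a union of finite blocks. A last layer which is a union of finite blocks can be dropped, with the same properties.
\end{lem}

\begin{proof}
Suppose that $E=E_1\sqcup E_2$ comes from an $L$-invariant partition of the components in $\widetilde\Gamma$. Then $V(E_1)=V(E)=0$, so $(P[E_1],E_1)$ and $(P,E_2)$ are block layers by Lemma \ref{lem tight}. Block triangular matrices show that the sum of their invariants $\tau$ is at least $\tau(P,E,L)$. We may therefore split the layer in this way, keeping $Y$ and $S$.

So assume that there is a single orbit $LC$ of components, and that $B$ is connected. The stabilizer $A$ of $C$ in $H$ is a quotient of $\pi_1(B)$, and $A\cap L$ has finite index in it. In particular $A\leqslant H'$.

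If $A\neq1$, choose $\chi\colon A\to\Z$ nonzero. Lemma \ref{lem weight} gives a weight $\omega\neq0$ and a $\chi$-equivariant function $h$ on $C$ with differences $\omega$. Take $H_1$ and $\psi$ from Lemma \ref{lem retract}, replace $L$ by $L\cap H_1$, and split again into orbits. The orbit of $gC$, for $g\in L$, is graded by $\psi(g^{-1}\cdot g)$.

If $A=1$, the layer is a union of finite blocks, and the cycles $ew_e^{-1}$ show that $\tau=0$. When it is the last layer, we mark the lifts of its blocks in $Y$, give them the lowest rank, and drop the layer. Condition (S4) persists by (S1), and $Y$ and $S$ are unchanged.
\end{proof}

\begin{thm} \label{thm cut}
Suppose that the last layer of a state is a graded block layer, and let $\varepsilon>0$. We can replace it by a seed layer followed by finitely many block layers of type $B_\omega$ and group $\ker\psi$, so that the value decreases and the waste increases by at most $\varepsilon$.
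\end{thm}

\begin{proof}
\emph{The new layers.} Let $L_0=\ker\psi$. Let $E^i$ be the set of edges of $E$ of height $i$, and put
$$E_i=E^0\cup\dots\cup E^i,\qquad P_i=P[E_i],\qquad V_i=V(E_i).$$
For $i>\max\omega$, the cells of height $i$ lie in $P_i$, and their $E^i$-parts form an injective square matrix by (K2). Hence the restriction $V_i\to V_{i-1}$ is injective. The dimensions of the $V_i$ are integers by (K1), so they are constant from some $i_0\geqslant \max\omega$ on. By Lemma \ref{lem tight}, $(P_i,E^i)$ is tight for $i>i_0$.

By (K1) we can choose a maximal independent family of $E_{i_0}$-parts of closed paths in $P_{i_0}$, and then a maximal independent set of columns. Let $S_1$ be the set of the other edges of $E_{i_0}$. This gives $(P_{i_0},E_{i_0})$ chosen cycles and sources $S_1$, and $|S_1/L_0|=\dim_{L_0}V_i$ for all $i\geqslant i_0$.

Now take $M\in\psi(L)$ large, and replace $L$ by $L_M=\psi^{-1}(M\Z)$. The new set $\G_M$ has density $\iota_M=O(1/M)$. The translates of $E_{M-1}$ by $L_M/L_0$ partition $E$. We replace the layer by the seed layer $(P_{i_0},E_{i_0},L_0,\G_M)$, followed by the block layers $(P_i,E^i,L_0,\G_M)$ for $i_0<i<M$. Condition (S1) holds. The price and the density of the seed layer are $O(1/M)$.

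Let $Q$ be the projection onto $V_{M-1}$, and put $k_M=-\ld_{L_0}Q_{S_1}$.

\smallskip
\emph{The loss in $\tau$.} We claim that
\begin{equation} \label{eq tau}
2\tau(P,E,L_M)\leqslant\sum_{i_0<i<M}2\tau(P_i,E^i,L_0)+k_M+O(1).
\end{equation}
For each $i$, choose cycles realizing $\tau(P_i,E^i,L_0)$ up to $1/M$, and add the chosen cycles of the seed. After translating, we regard their $E$-parts as the rows of a matrix over a common open subgroup of $L_M$, and we normalize determinants by the index.

The columns outside $L_MS_1$ form a block triangular square matrix $A$, with $\ld A\leqslant\sum_i\tau(P_i,E^i,L_0)+O(1)$. The kernel of all the rows contains the module induced from $V_{M-1}$, and equals it since the dimensions agree. Let $\Phi$ be the affiliated operator which recovers a vector of this kernel from its $L_MS_1$-part. Then $\ld(\Phi^*\Phi)=k_M$.

The chosen cells of the old layer form an injective matrix. By (K1), we can select $|S_1/L_0|$ of their $L_M$-orbits, forming a matrix $A'$ such that $A'\Phi$ is injective. The norm of $A'$ is bounded independently of $M$, so $\ld(A'\Phi)\leqslant k_M/2+O(1)$. Adding these rows gives an injective square matrix, whose $\ld$ is $\ld A+\ld(A'\Phi)$. This proves \eqref{eq tau}.

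\smallskip
\emph{The new network.} We define \emph{safe} finite blocks by induction on the rank. A block is safe if the loops of its rim lie in the normal subgroup of $\pi_1(Y)$ generated by the patch loops of the new list and the loops $ew_e^{-1}$ of safe blocks of lower rank. Let $Y_M$ be the cover of $Y$ defined by the normal closure of the new patch loops and of the loops $ew_e^{-1}$ of all safe blocks. Safe blocks lift to $Y_M$. We mark the edges of the other blocks as free, and obtain a state.

The edges of $E$ on a closed path of given length in $P$ have heights in an interval of bounded size. Such a path thus lies in an $L_M$-translate of $P_{M-1}$, unless it meets a set of edges of density $O(1/M)$. By the proof of Lemma \ref{lem state}, each loop of a rim is a finite product of conjugates of old patch loops and of loops $ew_e^{-1}$ of lower rank. By induction on the rank, the density of unsafe blocks tends to $0$. By (S4), the covers $Y_M\to Y$ then satisfy the hypothesis of Lemma \ref{lem kappa} (3).

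\smallskip
\emph{The gain in $\kappa$.} We also write $S$ and $S_1$ for the sets of edges of $Y_M$ lying over $S$ and over $\G_MS_1$. A gradient on $Y_M$ which vanishes on $S$ vanishes on all the earlier layers, by Lemma \ref{lem state} (2). Its restriction to a lifted component of a patch $gP_{M-1}$ therefore lies in $gV_{M-1}$. Hence $\Pi^0_{S_1}$ is at most the direct sum of the corresponding copies of $Q_{S_1}$, and $-\ld\Pi^0_{S_1}\geqslant\iota_Mk_M$.

The set $S'$ of the new state contains $S\cup S_1$. By Lemma \ref{lem kappa} (2) and (3),
$$\kappa(Y_M,S')\geqslant\kappa(Y_M,S)+\iota_Mk_M\geqslant\kappa(Y,S)+\iota_Mk_M-o(1).$$
Multiplying \eqref{eq tau} by $\iota_M$, we see that the value decreases by at most $o(1)$ as $M\to\infty$. The waste increases by $o(1)$.
\end{proof}

\section{Removing a seed layer} \label{s seed}

\begin{thm} \label{thm seed}
Suppose that the last layer of a state is a seed layer, and let $\varepsilon>0$. We can drop it, so that the value decreases and the waste increases by at most $\varepsilon$.
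\end{thm}

\begin{proof}
Compute $\kappa$ for $D_n$ and $D_{n-1}$ by Lemma \ref{lem kappa} (1) and Lemma \ref{lem state} (2). The inequalities of Fischer and Hadamard give
$$\kappa(D_n,S\cap D_n)\leqslant\kappa(D_{n-1},S\cap D_{n-1})+2\iota\sum_j\log\ell_j .$$
The first term on the right depends only on the first $n-1$ layers. Apply Proposition \ref{prop free}, and then Lemma \ref{lem state} (3) to both states. We find that $\kappa(Y,S)$ decreases by at most the price of the layer plus $\varepsilon$.
\end{proof}

\section{The volume inequality} \label{s main}

\begin{lem} \label{lem start}
There is a state with waste $0$ and value at least $\vol(K')/3\pi$, whose only layer is a graded block layer with $\ker\psi=H'$.
\end{lem}

\begin{proof}
Take $Y=P=X$ and $L=\G=H$, and let $E$ be the set of all $z$-edges. The $t$-edges form lines, which carry no nonzero $\ell^2$-cycle, so $(P,E)$ is tight. With all the cells, this is a block layer of type $\Gamma$. By Definition \ref{def coherent} it is graded, with $\psi=-\phi$. It remains to see that $\tau\geqslant\vol(K')/6\pi$.

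Take a deficiency one presentation of $H$ with generators $x_j$, and add the generators $t,z_1,\ldots,z_k$ by Tietze moves. Let $F^+$ be its Fox matrix without the column of $t$. Let $A$ be a matrix over $\Z L_1$ as in the definition of $\tau$. Add to its rows the cycles which express each $x_j$-edge as a path in $X$. On the edges other than $t$-edges, we get an injective square matrix with the same determinant as $A$. Every cycle is an integer combination of relators, so this matrix equals $A_1F^+$ for a square matrix $A_1$ over $\Z L_1$. By (K3) and (K4), $\ld_{L_1}A\geqslant[H:L_1]\vol(K')/6\pi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
By Example \ref{ex alternating} it suffices to prove Theorem \ref{general}.

A last block layer of coherent type $B$, with $L\leqslant H'$, can be removed with arbitrarily small loss of value and increase of waste. This follows by induction on the number of edges of $B$ from Lemma \ref{lem split} and Theorems \ref{thm cut} and \ref{thm seed}, since $B_\omega$ is smaller than $B$ when $\omega\neq0$. Starting from Lemma \ref{lem start} and Theorem \ref{thm cut}, we thus obtain for each $\varepsilon>0$ a state $Y_\varepsilon$ with no layers, with waste at most $\varepsilon$, and with
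$$\kappa(Y_\varepsilon,S)\geqslant\vol(K')/3\pi-\varepsilon .$$

In this state $N$ is a spanning tree with edge set $S$. Let $\partial_\varepsilon$ be the matrix of the cells of the finite blocks. Its columns outside $S$ form a block triangular matrix, whose diagonal blocks are nonsingular finite integer matrices. Hence its rows span $Z(Y_\varepsilon)$, and Lemma \ref{lem kappa} (1) gives
$$\kappa(Y_\varepsilon,S)\leqslant\ld(\partial_\varepsilon\partial_\varepsilon^*).$$

We claim that every closed path of $Y_\varepsilon$ spells the trivial element of $G$. This holds in $N$, and we add the finite blocks by increasing rank. For a block $U$, the natural map $\pi_1(U)\to G$ kills $\pi_1(R)$ by induction. Its image has finite abelianization because $H_1(U,R)$ is finite. Since $G$ is locally indicable, this image is trivial. So $e=w_e$ in $G$, which proves the claim.

On the other hand, each relator spells a closed path at all vertices outside a set of density $\varepsilon$. Therefore $Y_\varepsilon$, with the cells of its blocks, converges locally to the Cayley graph of $G$ with all its cells. Let $u$ be the column of Fox derivatives with respect to $t$. For every $\delta>0$,
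$$\frac{\vol(K')}{3\pi}\leqslant\lim_{\varepsilon\to0}\ld(\delta+\partial_\varepsilon\partial_\varepsilon^*)=\ld_G(\delta+FF^*+c^{-1}uu^*).$$
As $c\to\infty$ and then $\delta\to0$, the right side tends to $2\ld_GF$. This equals $\vol(K)/3\pi$ by (K2) and (K4).
\end{proof}

\section{Proof of Proposition \ref{prop free}} \label{s free}

We will tie each edge of the seed layer to a copy of itself, and then loosen the ties by many sparse covers of prime degree.

\subsection{Spanning trees of a cyclic cover}

We write $\st(\Omega)$ for the weighted number of spanning trees of a finite graph $\Omega$.

\begin{lem} \label{lem trees}
Let $\Omega$ be a finite connected graph with conductances at least $1$. Let $\Omega'$ be the cover defined by a cochain $\alpha$ with values in $\F_p$. If $\alpha$ is nonzero on a closed path of length $\ell$, then $\st(\Omega')\geqslant\ell^{-2(p-1)}\st(\Omega)^p$.
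\end{lem}

\begin{proof}
For $\zeta^p=1$, let $\Delta_\zeta$ be the Laplacian twisted by $\zeta^\alpha$. The matrix-tree theorem gives $\st(\Omega')=p^{-1}\st(\Omega)\prod_{\zeta\neq1}\det\Delta_\zeta$.

Delete the row and the column of a vertex $v$ of the closed path. The remaining matrix is $\Theta(1-W_\zeta)$, where $\Theta$ is the diagonal matrix of weighted degrees. We have $|W_\zeta|\leqslant W_1$ entrywise, and $W_1$ has spectral radius less than $1$. Since $\log\det(1-W_\zeta)=-\sum_m\tr(W_\zeta^m)/m$, this minor is at least its value at $\zeta=1$, which is $\st(\Omega)$.

The quotient of $\det\Delta_\zeta$ by this minor is the least twisted energy of a function equal to $1$ at $v$. If $a\neq0$ is the value of $\alpha$ on the path, the twisted differences along the path have total modulus at least $|1-\zeta^a|$. So the energy is at least $|1-\zeta^a|^2/\ell^2$. We conclude with $\prod_{\zeta\neq1}|1-\zeta^a|^2=p^2$.
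\end{proof}

\subsection{Ties and moves}

Fix a large prime $p>\nu!$. In the rest of this section, $C$ denotes constants which depend only on the presentation.

We consider networks whose edges are divided into a connected spanning subgraph $N$ and a set $T$. The graph $N$ contains a subgraph $D$ whose components are copies of those of $D_n$, and every other edge of $N$ separates $N$. The set $T$ is partitioned into ranked finite blocks and ranked ties. A \emph{tie} is an edge $e$ together with a closed path which runs once through $e$, and otherwise through $N$ and edges of lower rank. Each tie has a \emph{level} $i\geqslant0$.

To begin, we double each edge of the last layer. The old edge stays in $D$ and is called a \emph{phantom}. The new edge replaces it in all the cells. It is a tie of level $0$ and of lowest rank, whose closed path has length $2$. This enlarges $T$, so $I(T|N)$ does not decrease.

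The \emph{signal} of a tie $e_0$ is the following $\F_p$-cochain $\alpha$. It vanishes on $N$, equals $1$ on $e_0$, and sums to $0$ on the cells of all finite blocks and on the paths of all other ties. These conditions determine $\alpha$ rank by rank, because the matrix of each finite block is invertible modulo $p$.

A \emph{move} starts from an invariant set of ties which are far apart, so that no block or tie meets the supports of two of their signals. At each selected tie we attach a loop of order $p$, and we take the associated free product cover $Y^+$. This is a tree of copies of the network, in which each selected tie of each copy lies on a \emph{necklace} of $p$ cyclically ordered copies. For each $e$ in the support of the signal $\alpha$ of this tie, we move the terminal vertex of $e$ by $\alpha(e)$ steps along the necklace. Forgetting the attached loops, we get a regular cover of the old network. We update its structure as follows.

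\begin{itemize}
\item On each necklace, the path of the selected tie lifts to one closed path, $p$ times longer. A random lift of $e_0$ becomes a tie with this path, one level higher. The other $p-1$ lifts are added to the copies of $N$, and thereby form the new graph $N$.
\item The other ties lift to ties. A finite block $U$ lifts to finite blocks, unless a signal is nonzero in $H^1(U;\F_p)$.
\item Suppose that a signal is nonzero in $H^1(U;\F_p)=H^1(B;\F_p)$. By the pigeonhole principle, some nonzero multiple of this class is represented by an integer cochain bounded by $2p^{1-1/\nu}$. By Lemma \ref{lem weight}, it is represented by a weight $\omega\neq0$ with $\omega\leqslant Cp^{1-1/\nu}$. On the $p$-fold cover of $B$, choose at random a height in $\{0,\ldots,p-1\}$ whose differences are $\omega$ modulo $p$. The lifts of the components of $B_\omega$ of height at least $\max\omega$ become finite blocks, ranked by height. Each remaining edge becomes a tie of level $0$, ranked below these blocks. Its path is closed up in the preimage of the rim of $U$, which is connected because $H^1(U;\F_p)=H^1(R;\F_p)$. This path has length at most $Cp$.
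\end{itemize}

The type of a block shrinks each time the last case occurs, so this happens at most $\nu$ times to any given edge. The following bounds therefore hold through any sequence of moves.

\begin{itemize}
\item[(a)] The number of ranks is at most $p^\nu$ times the initial one.
\item[(b)] The ties created from blocks have total density $d'\leqslant Cp^{-1/\nu}$.
\item[(c)] The ties of level $i$ which are ever selected have total density at most $dp^{-i}$ for those coming from the seed layer, and $d'p^{-i}$ for the others. Their lengths are at most $2p^i$ and $Cp^{i+1}$ respectively.
\end{itemize}

\subsection{The effect of one move}

\begin{lem} \label{lem move}
Fix the initial state, $p$, and an integer $m$. There is a distance $r$ with the following property. Suppose that all ties have level at most $m$, and that the selected ties are at mutual distances at least $r$. Then the move lowers $I(T|N)$ by at most the density of the selected ties, a tie of length $\ell$ being counted with weight $2\log\ell+1$.
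\end{lem}

\begin{proof}
Here \emph{bounded} means bounded in terms of the fixed data. By (a) and (c), the supports of the signals have bounded diameter, and the paths $\gamma_e$ can be taken of bounded length before and after the move.

On $Y^+$, let $\mathcal M$ be the direct sum of the copies of the old matrix $1+\mathcal R$. Let $\mathcal M'$ be the new matrix $1+\mathcal R$, extended by the identity on the edges which have joined $N$. Edges before and after the move are identified through their initial vertices. The change of $I$ is $\tr(\log \mathcal M'-\log \mathcal M)$, and both spectra lie in a bounded interval $[1,\Lambda]$.

Let $W$ be the set of lifts of the supports of the selected signals. For $e\notin W$ the path $\gamma_e$ lifts to a copy of $N$. Hence $\mathcal M'-\mathcal M$ is supported on the rows and columns of $W$. The two spectral distribution functions then differ by at most twice the density of $W$. Choose a polynomial $g$ with $\int_1^\Lambda|(\log-g)'|\leqslant\eta$. Replacing $\log$ by $g$ causes an error $O(\eta)$ for each necklace.

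By telescoping, $\tr(g(\mathcal M')-g(\mathcal M))=\tr(1_W\Xi)$, where $\Xi$ is a fixed noncommutative polynomial in $\mathcal M$, $\mathcal M'$ and $1_W$. Each necklace contributes the sum $\sigma$ of the diagonal entries of $\Xi$ over its own part of $W$. We estimate $\sigma$ in two steps.

First, let $\sigma_1$ be the same sum in the $p$-fold cover defined by this one signal. The matrices in the two situations agree on a ball around the necklace, whose radius tends to infinity with $r$. Moreover $\Pi^N$ is the direct sum of an identity and of the projections for the components of $D$. By Lemma \ref{lem state} (1), these components have finitely many types of edges. Thus the $\ell^2$-norm of a column of $\mathcal M$ or $\mathcal M'$ outside a ball around its index tends uniformly to $0$ with the radius. Truncating the factors of each monomial of $\Xi$ in turn, we get $|\sigma-\sigma_1|\leqslant\eta$ for $r$ large, uniformly.

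Secondly, exhaust the old graph $N$ by finite connected subgraphs $N_j$. Let $\Omega_j$ be the union of $N_j$ and the edges $e\in T$ with $\gamma_e\subset N_j$, and let $\Omega_j'$ be its $p$-fold cover. For large $j$ we get finite matrices $\mathcal M_j$ and $\mathcal M_j'$, with spectra in $[1,\Lambda]$. They converge strongly to the matrices of the $p$-fold cover, since $\Pi^{N_j}\to\Pi^N$. So the ordinary trace of $g(\mathcal M_j')-g(\mathcal M_j)$ tends to $\sigma_1$. By the same rank estimate, it differs from $\log(\det \mathcal M_j'/\det \mathcal M_j)$ by $O(\eta)$.

The union of $p$ copies of $N_j$ and of $p-1$ separating edges has $\st(N_j)^p$ spanning trees. The matrix-tree theorem thus gives
$$\det \mathcal M_j=\frac{\st(\Omega_j)^p}{\st(N_j)^p},\qquad\det \mathcal M_j'=\frac{\st(\Omega_j')}{\st(N_j)^p}.$$
By Lemma \ref{lem trees}, each necklace lowers $I$ by at most $2(p-1)\log\ell+O(\eta)$. The density of necklaces is $1/p$ times that of the selected ties. It remains to take $\eta$ small, and then $r$ large.
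\end{proof}

\subsection{End of the proof}

Fix $m$, and take $r$ from Lemma \ref{lem move}. We perform moves repeatedly. Each time we use independent random labels to select a maximal $r$-separated set of ties of level less than $m$. This set contains a proportion of those ties which is bounded below. By (c), the total density of all the selected ties is finite. So after finitely many moves the ties of level less than $m$ have density at most $p^{-m}$, and we stop. All ties together then have density at most $Cp^{-m}$.

By Lemma \ref{lem move}, (b) and (c), the number $I$ has decreased by at most
$$d\sum_{i\geqslant0}\frac{2\log(2p^i)+1}{p^i}+d'\sum_{i\geqslant0}\frac{2\log(Cp^{i+1})+1}{p^i}\leqslant8d+Cp^{-1/\nu}\log p .$$

Now remove from $T$ all the ties, and then, by increasing rank, every finite block whose rim meets a removed edge. By (a), the removed edges have density $O(p^{-m})$, and their paths $\gamma_e$ have length $e^{O(m)}$. The implied constants depend on $p$ and on the state, but not on $m$. By the inequalities of Fischer and Hadamard, $I$ decreases by $O(mp^{-m})$.

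Let $T'$ be the remaining set. Its paths $\gamma_e$ can be obtained by substituting the paths $w_e$ repeatedly, so they avoid the phantoms. We delete the phantoms, which does not decrease $I$. Finally we put the removed edges back as separating edges. That is, we pass to the cover defined by the normal closure of the closed paths which avoid them, and we add them to $N$. This does not change $I$.

The resulting network covers $X$. Its graph $N'$ consists of copies of the components of $D_{n-1}$, joined by separating edges, which we mark as free. It is thus a state for the first $n-1$ layers. The waste has increased by at most $d'+O(p^{-m})$. Taking $p$ large and then $m$ large proves Proposition \ref{prop free}. \qed

\section{Open Questions} \label{s open}

(1) Does Theorem \ref{main} hold for every knot $K$? Coherence ensures that every type of block met in the proof has nonzero determinant. A relation $uau^{-1}=b$ with unknown $u$, where $a$ and $b$ die in $H$, is a block without this property, and signals need not extend across it.

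\medskip

(2) Can $K'$ be any satellite knot? The hypothesis on $K'$ is used only in Lemma \ref{lem retract}.

\medskip

(3) If $K$ and $K'$ are both hyperbolic and have the same volume, must the epimorphism in Theorem \ref{main} be an isomorphism?

\end{document}
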